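\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\eee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\me}{\mathbb E}
\newcommand{\mmp}{\mathbb P}
\newcommand{\mr}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Small deviations and the Mertens conjecture\\ for random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M(x)$ be the summatory function of a Rademacher random multiplicative function. It is known that the analogue of the Mertens conjecture fails almost surely. We determine how long it can survive: the probability that $|M(x)|\le x^{1/2}$ for all $x$ between a large constant and $X$ is $\exp(-(\log\log X)^{1/2+o(1)})$. For a simple random walk this probability decays as a power of $X$. More generally, for each $a<1/4$, the probability that $|M(x)|$ stays below $x^{1/2}(\log\log x)^a$ up to $X$ is $\exp(-(\log\log X)^{1/2-2a+o(1)})$. The upper bound rests on a concentration inequality for the critical chaos of a random Euler product. The lower bound comes from balancing the prime signs in short blocks. We deduce an unconditional counterpart for the M\"obius function twisted by Legendre symbols.
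\end{abstract}

\section{Introduction and main results}

Attach to the primes independent random signs $f(p)$, each equal to $1$ or $-1$ with probability $1/2$. With $\mu$ denoting the M\"obius function, put
$$f(n)=(\mu(n))^2\prod_{p\mid n}f(p)\quad\text{and}\quad M(x)=\sum_{n\le x}f(n).$$
Then $f$ is a \emph{Rademacher random multiplicative function}, and $\mu$ is the realization in which all the signs are negative.

Mertens conjectured that $|\sum_{n\le x}\mu(n)|<x^{1/2}$ for $x>1$. Odlyzko and te Riele \cite{OtR} disproved this without exhibiting a counterexample. The same inequality fails almost surely (a.s.) for $M$, even with an arbitrary constant on the right. We ask how likely it is to hold up to a given point $X$.

\subsection{A short survey of related results}

The model is due to Wintner \cite{Wintner}, who showed that $M(x)=O(x^{1/2+\varepsilon})$ a.s. Harper \cite{H23} proved that, a.s., $|M(x)|$ exceeds $x^{1/2}(\log\log x)^{1/4-\varepsilon}$ for arbitrarily large $x$. This was the first proof that $M(x)=O(x^{1/2})$ fails. After the work of Lau, Tenenbaum and Wu \cite{LTW} and Caich \cite{Caich}, among others, the matching upper bound with exponent $1/4+\varepsilon$ was obtained by Durkan and Pearce-Crump \cite{DPC} and by Verreault \cite{Ver}. Buraczewski and Iksanov proved self-normalized laws of the iterated logarithm, for the sum over integers with a large prime factor in \cite{BI1} and for the full sum in \cite{BI2}.

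These theorems say little about the probability that the large fluctuations have not yet appeared by time $X$. Their lower bounds use Proposition~1 of \cite{H23}, which bounds a conditional variance from below. At the level needed to violate the Mertens inequality, its exceptional probability is a small power of $1/\log\log X$. We know of no earlier estimate of the correct order, from above or from below.

The corresponding questions for the conjectures of P\'olya and Tur\'an have been studied for completely multiplicative random signs by Kalmynin \cite{Kal}, Angelo and Xu \cite{AX1,AX2} and Kucheriaviy \cite{Kuch}. For sums of independent signs the problem is classical. The probability of staying inside a square root boundary up to $X$ decays as a power of $X$, see Breiman \cite{Breiman}.

\subsection{Main results}

Fix $a<1/4$, $K>0$ and $x_0\ge16$, and consider the event
$$\mathcal E=\mathcal E(X):=\big\{|M(x)|\le Kx^{1/2}(\log\log x)^a\text{ for all }x_0\le x\le X\big\}.$$

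\begin{theorem}\label{thm:main}
If $x_0$ is large enough in terms of $a$ and $K$, then
$$-\log\mmp(\mathcal E(X))=(\log\log X)^{1/2-2a}(\log\log\log X)^{O(1)},\quad X\to\infty.$$
For all sufficiently large $X$, the exponent $O(1)$ lies between $-100$ and $100$.
\end{theorem}

The exponent $1/2-2a$ vanishes at $a=1/4$, the scale of the a.s.\ fluctuations. The case $a=0$ answers the question posed above.

\begin{corollary}\label{cor:first}
Let $x_0$ be large in terms of $K$, and put $x_*:=\inf\{x\ge x_0:|M(x)|>Kx^{1/2}\}$. Then
$$\mmp\{x_*>X\}=\exp\big(-(\log\log X)^{1/2+o(1)}\big).$$
In particular, $\log\log x_*$ has moments of all orders, whereas $\me[(\log x_*)^\varepsilon]=\infty$ for each $\varepsilon>0$.
\end{corollary}

Thus multiplicativity changes the chance that a Mertens inequality survives to $X$ from a negative power of $X$ to something larger than every negative power of $\log X$. A probability this large can be detected among genuine characters.

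\begin{corollary}\label{cor:legendre}
There is an absolute constant $\eta>0$ with the following property. Let $x_0$ be large in terms of $K$. The proportion of primes $q\in(Q,2Q]$ for which
\begin{equation}\label{eq:legendre}
\Big|\sum_{n\le x}\mu(n)\Big(\frac nq\Big)\Big|\le Kx^{1/2}\quad\text{for all }x_0\le x\le\exp((\log Q)^\eta)
\end{equation}
is $\exp(-(\log\log Q)^{1/2+o(1)})$ as $Q\to\infty$. In particular, the inequality holds for all $x\ge x_0$ for at most this proportion of the primes $q$.
\end{corollary}

We do not determine the power of $\log\log\log X$ in Theorem~\ref{thm:main}, we give no numerical value of $x_0$, and we prove nothing about the untwisted M\"obius function.

\subsection{Discussion of the proofs}

Throughout the paper,
$$U:=\log X,\qquad N:=\log U,\qquad \ell:=\log N,\qquad \Lambda:=N^{1/2-2a}.$$

\paragraph{Where the exponent comes from.}
Given the small primes, $x^{-1/2}M(x)$ typically has variance of order $N^{-1/2}$, see \cite{H20}. There are about $\eee^N$ nearly independent values of $x\le X$, so the maximum is of order $N^{1/4}$. The variance is a mean square of an Euler product, to which the primes up to $\eee^L$ normally contribute a factor of about $L$. On a bounded piece of the critical line, their product has only about $L$ degrees of freedom. Making it flat should therefore have probability roughly $\eee^{-L}$, and should reduce the maximum to $N^{1/4}L^{-1/2}$. This equals $N^a$ when $L=\Lambda$.

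\paragraph{Relation to earlier methods.}
Lower tails of this kind are known for Gaussian multiplicative chaos built from a field of spatial mean zero \cite{BOW,LRV,Remy}. Applying Jensen's inequality at one scale and concentration beyond it is the strategy of Lacoin, Rhodes and Vargas \cite{LRV}. Barriers, tilting and ballot estimates for Euler products come from Harper \cite{H20}. Conditioning and selecting weakly correlated sums is the scheme of \cite{H23,BI1}. In the lower bound we use the largest prime factor martingale and the stopped maximal energies of \cite{Caich,DPC,Ver}. The new ingredients are Proposition~\ref{prop:spread} and the construction and analysis of the conditioned measure in Section~\ref{sec:lower}.

\paragraph{Outline of the proofs.}
{\sc Upper bound} (Sections~\ref{sec:upper} and~\ref{sec:spread}). We construct a measure dominated by the Euler chaos whose mass and Fourier transform are exponentially concentrated. It supplies both the variance and the decorrelation needed for a large maximum. {\sc Lower bound} (Section~\ref{sec:lower}). We require the signs to nearly cancel in short blocks of primes. The conditioned law is a mixture of product measures indexed by random matchings, so martingale methods remain available. Corollary~\ref{cor:legendre} is proved in Section~\ref{sec:legendre}.

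\subsection{Notation and standard estimates}

The letters $p,q$ denote primes, and $P(n)$ is the largest prime factor of $n$, with $P(1)=1$. We put $\F_y=\sigma(f(p):p\le y)$ and write $\mmp_y$ for probability given $\F_y$. Positive constants $c,C$ and those implied by $O$, $\ll$ and $\asymp$ may depend on $a$ and $K$. The number $X$ is large in terms of $a$, $K$ and $x_0$. A dyadic number is a power of $2$. Put
$$m(u):=\eee^{-u/2}M(\eee^u),\quad m_z(u):=\eee^{-u/2}\sum_{n\le\eee^u,\,P(n)\le z}f(n),\quad F_z(s):=\prod_{p\le z}\big(1+f(p)p^{-1/2-s}\big).$$
Both $m$ and $m_z$ vanish for $u<0$, they agree for $u\le\log z$, and $\me[m_z(u)^2]\le1$. Also,
\begin{equation}\label{eq:laplace}
\int_0^\infty m_z(u)\eee^{-su}\dd u=\frac{F_z(s)}{1/2+s},\quad \operatorname{Re}s\ge0.
\end{equation}
By orthogonality, $F_z(\ii t)/F_y(\ii t)$ and its derivative have second moments $O(\log z)$ and $O((\log z)^3)$. As in the proof of Lemma~6.5 in \cite{BI1}, the fundamental theorem of calculus then gives
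\begin{equation}\label{eq:sup}
\me\sup_{|t|\le T}|F_z(\ii t)/F_y(\ii t)|^2\ll T(\log z)^2,\quad 1\le y\le z,\ z\ge2,\ T\ge1.
\end{equation}

We use the estimates of Chebyshev and Mertens without comment. The prime number theorem gives (Lemma~6.1 in \cite{BI1})
\begin{equation}\label{eq:osc}
\sum_{y<p\le z}\frac{\cos(2t\log p)}p=\int_{\log y}^{\log z}\frac{\cos(2tv)}v\dd v+O\big((1+|t|)\eee^{-c(\log y)^{1/2}}\big),\quad 3\le y<z.
\end{equation}
The integral is $O(1/(|t|\log y))$ and is bounded below by an absolute constant. Estimating trivially the primes up to $\exp(C(\log(3+|t|))^2)$, we obtain, for all $1\le y<z$,
\begin{equation}\label{eq:osclow}
\sum_{y<p\le z}\frac{\cos(2t\log p)}p\ge-2\log\log(3+|t|)-C.
\end{equation}
The Brun--Titchmarsh inequality \cite{MV} implies
\begin{equation}\label{eq:BT}
\sum_{|\log p-v|\le\delta}p^{-1}\ll\delta/v,\quad v\ge1,\ \eee^{-v/2}\le\delta\le1.
\end{equation}
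By Ingham's theorem \cite{Ingham}, the interval $(x,x+h]$ contains $(1+o(1))h/\log x$ primes, uniformly for $x^{2/3}\le h\le x$.

Finally, let $H$ be a function of finitely many independent symmetric signs, and let $H^{(p)}$ be its value after the sign with index $p$ is reversed. By Theorem~6.7 in \cite{BLM},
\begin{equation}\label{eq:cube}
\text{if always }\sum_p\big((H-H^{(p)})^+\big)^2\le v,\quad\text{then}\quad\mmp\{H>\me H+r\}\le\eee^{-r^2/(2v)},\quad r>0.
\end{equation}

\section{Proof of Theorem~\ref{thm:main} -- the upper bound}\label{sec:upper}

\begin{proposition}\label{prop:upper}
For each fixed $x_0\ge16$ and all large $X$, we have $\mmp(\mathcal E)\le\exp(-\Lambda\ell^{-90})$.
\end{proposition}

In this section and the next one, put
$$L:=\Lambda\ell^{-7},\quad V:=\eee^{N/2},\quad \sigma:=1/V,\quad R:=\lfloor V^{1/2}\rfloor,\quad \mathcal T:=[\ell^{-3},\ell^3],\quad r_p:=p^{-1/2-\sigma}.$$
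Note that $\log L\asymp\ell$. For $2\le z\le X$, define
$$\lambda(z):=\exp\Big(\sum_{p\le z}r_p^2\Big)\asymp\min(\log z,V)\quad\text{and}\quad D_z(t):=\frac{|F_z(\sigma+\ii t)|^2}{(1+t^2)\lambda(z)}.$$
For a function $\rho\ge0$ on $\mathcal T$, write $\|\rho\|$ for its integral. We call $\rho$ \emph{$(z,\kappa)$-spread} if
$$\|\rho\|>0,\qquad \rho\le D_z\qquad\text{and}\qquad\sup\rho\le\lambda(z)\|\rho\|/\kappa.$$
The last condition implies that each interval of length $1/\lambda(z)$ carries at most a fraction $1/\kappa$ of the mass. The next result, proved in Section~\ref{sec:spread}, passes from one Euler product to a longer one with a failure probability exponentially small in $\kappa$.

\begin{proposition}\label{prop:spread}
Let $\eee^L\le y<z\le X$ and assume that $d:=\log(\lambda(z)/\lambda(y))\ge\ell$. There is an $\F_z$-measurable function $\Gamma\ge0$ on $\mathcal T$ such that, for a constant $c_0>0$,
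\begin{equation}\label{eq:Gamma}
\Gamma\le\exp(d-d^{1/2})\quad\text{and}\quad c_0d^{-1/2}\,\Gamma D_y\le D_z.
\end{equation}
Moreover, if $\rho$ and $u\in\mr$ are $\F_y$-measurable and $0<\varepsilon\le1$, then, on the event that $\rho$ is $(y,\kappa)$-spread,
\begin{equation}\label{eq:conc}
\mmp_y\Big\{\Big|\int_{\mathcal T}\rho(t)(\Gamma(t)-1)\cos(ut)\dd t\Big|>\varepsilon\|\rho\|\Big\}\le4d\exp\big(-c\varepsilon^2\kappa d^{-18}\big).
\end{equation}
\end{proposition}

We need a sampling inequality for $\widehat h(v):=\int h(t)\eee^{-\ii tv}\dd t$. Since $\sup_{[j,j+1]}|\widehat h|^2\le2\int_j^{j+1}(|\widehat h|^2+|\widehat h'|^2)$, Plancherel's theorem gives, for any $b_p\ge0$,
\begin{equation}\label{eq:sample}
\sum_pb_p|\widehat h(\log p)|^2\ll\Big(\sup_{j\ge0}\sum_{j<\log p\le j+1}b_p\Big)\int(1+t^2)|h(t)|^2\dd t.
\end{equation}
Let $\mathcal E'$ be the part of $\mathcal E$ on which $\int_U^\infty m_X(u)^2\eee^{-2\sigma u}\dd u\le1$. As $\sigma U=V$, Markov's inequality shows that $\mmp(\mathcal E\setminus\mathcal E')\le V\eee^{-2V}\le\eee^{-L}$. On $\mathcal E$ we also have $|m(u)|\le N$ for all $u\le U$.

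\begin{lemma}\label{lem:jensen}
Put $y=\eee^L$. There is an $\F_y$-measurable function $\rho_0$ which, on $\mathcal E'$ outside an event of probability $\eee^{-L}$, is $(y,L\ell^{-3})$-spread and satisfies $\|\rho_0\|\gg L^{-1}\ell^{-2}$.
\end{lemma}
\begin{proof}
Put $g(t):=\log|F_y(\sigma+\ii t)|$ and $\varphi(t):=(4\pi)^{-1}(\sin(t/4)/(t/4))^2$. The probability density $\varphi$ has Fourier transform supported in $[-1/2,1/2]$. All frequencies in the absolutely convergent expansion of $g$ have modulus at least $\log2$. Hence $\int g\varphi=0$.

Next we bound $g$ from above. On $\mathcal E'$, formula \eqref{eq:laplace} and the Cauchy--Schwarz inequality give $|F_X(1/L+\ii t)|\ll(1+|t|)NL$. Expanding the logarithms of both products, we infer
$$g(t)\le C\ell+\log(1+|t|)+\Delta(t),\quad\text{where }\Delta(t):=\sum_{p\le X}f(p)e_p\cos(t\log p)$$
and $e_p:=p^{-1/2}(p^{-\sigma}\1_{\{p\le y\}}-p^{-1/L})$. For $p\le y$ we have $|e_p|\le p^{-1/2}(\log p)/L$. Therefore $\sum e_p^2\ll1$ and $\sum_{j<\log p\le j+1}e_p^2\ll1/L$ for all $j$.

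Let $H$ be the norm of $\Delta$ in $L^2(\varphi)$, so that $\me H\ll1$. If $H>0$, put $h=\varphi\Delta/H$. Then $H-H^{(p)}\le2|e_p\widehat h(\log p)|$ and $\int(1+t^2)h^2\ll1$. By \eqref{eq:sample} and \eqref{eq:cube}, $H\le C$ outside an event of probability $\eee^{-L}$. In that case $g^+$ has norm $O(\ell)$ in $L^2(\varphi)$, and
$$1=\int(g+1)\varphi\le\int_{\{g\ge-1\}}(g^++1)\varphi\ll\ell\Big(\int_{\{g\ge-1\}}\varphi\Big)^{1/2}.$$
The function $g$ is even, and the set $\{|t|\notin\mathcal T\}$ has $\varphi$-measure $O(\ell^{-3})$. Thus the function
$$\rho_0(t):=\frac{\eee^{-2}\1_{\{g(t)\ge-1\}}}{(1+t^2)\lambda(y)},\quad t\in\mathcal T,$$
has $\|\rho_0\|\gg L^{-1}\ell^{-2}$. Since $\rho_0\le D_y$ and $\sup\rho_0\ll1/L$, it is $(y,L\ell^{-3})$-spread.
\end{proof}

\begin{lemma}\label{lem:density}
There are $\F_{\exp(V)}$-measurable points $h_1,\dots,h_R\in[0,V]$ with the following property. On $\mathcal E'$, outside an event of probability $2\exp(-L\ell^{-76})$, there is a function $0\le\rho_2\le D_X$ on $\mathcal T$ such that
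$$\|\rho_2\|\gg L^{-1}\ell^{-4}N^{-1/2}\quad\text{and}\quad\int\rho_2(t)\cos((h_i-h_j)t)\dd t\le3\|\rho_2\|/L\quad\text{for }i\ne j.$$
\end{lemma}
\begin{proof}
Start from Lemma~\ref{lem:jensen} and apply Proposition~\ref{prop:spread} with $u=0$, $\varepsilon=1/2$ and the least $z=z_1$ for which $d\ge\ell^4$. Then $z_1\le\eee^V$. Put $\rho_1:=c_0d^{-1/2}\Gamma\rho_0$. Outside an event of probability $\exp(-L\ell^{-76})$, we have $\|\rho_1\|\ge c_0d^{-1/2}\|\rho_0\|/2\gg L^{-1}\ell^{-4}$, and \eqref{eq:Gamma} shows that $\rho_1$ is $(z_1,\exp(\ell^2))$-spread.

By Plancherel's theorem, $\int|\widehat\rho_1|^2\le2\pi\lambda(z_1)\|\rho_1\|^2$. The symmetric set on which $|\widehat\rho_1|>\|\rho_1\|/L$ therefore has measure at most $2\pi L^2\lambda(z_1)<V^{1/2}$. Choose $h_1,\dots,h_R\in[0,V]$ one at a time so that no difference $h_i-h_j$ with $i\ne j$ lies in this set. If this is impossible, put $h_i=0$ for all $i$.

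Apply Proposition~\ref{prop:spread} again, to $\rho_1$, with $y=z_1$, $z=X$, $\varepsilon=1/L$ and each $u=h_i-h_j$, including $u=0$. Now $d\sim N/2$, and the total failure probability is at most $4NR^2\exp(-c\eee^{\ell^2}L^{-2}N^{-18})\le\eee^{-L}$. The function $\rho_2:=c_0d^{-1/2}\Gamma\rho_1$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Put $W:=\ell^2V$ and $u_i:=100W-h_i$. Since $N/2\le\log u_i\le N$, on $\mathcal E$ we have $|m(u_i)|\le b:=2^{|a|}KN^a$ for all $i$.

{\sc Step 1. Gaussian approximation.} Let $\mathcal P$ be the set of primes for which $w_p:=100W-\log p$ lies in $[0,W)$, and condition on all the other signs. An integer $n\le\eee^{100W}$ has at most one prime factor in $\mathcal P$. Hence
$$m(u_i)=\beta_i+\sum_{p\in\mathcal P}f(p)p^{-1/2}m(w_p-h_i),$$
where $\beta_i$, $h_i$ and $m(w_p-h_i)$ are fixed by the conditioning, and $|m(w_p-h_i)|\le\eee^{W/2}$. Let $\chi:\mr\to[0,1]$ be a fixed smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. In the expectation of $\prod_i\chi(|m(u_i)|/b-1)$, replace the signs $f(p)$, $p\in\mathcal P$, one at a time by standard normal variables. By Taylor's formula, the total error is
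$$\ll\sum_{p\in\mathcal P}\big(Rp^{-1/2}\eee^{W/2}/b\big)^3=o(\eee^{-W}).$$
By Anderson's inequality, the probability that a centred Gaussian vector lies in a symmetric convex set does not increase when the vector is shifted or its covariance form is increased. The conditional probability of $\mathcal E$ is thus at most $\eee^{-W}$ plus the probability that $[-2b,2b]^R$ contains a centred Gaussian vector with covariance form
$$\Sigma(\alpha):=\sum_{p\in\mathcal P}p^{-1}\psi_\alpha(w_p)^2,\quad\text{where }\psi_\alpha(w):=\sum_i\alpha_im_X(w-h_i),\quad\alpha\in\mr^R.$$

{\sc Step 2. From primes to an integral.} Divide $[0,W]$ into intervals of equal length $\delta\in[\eee^{-10W},2\eee^{-10W}]$. Let $\mathcal W$ be the union of those whose closures contain none of the points $h_i+\log n$, $n\ge1$. The others have total length at most $4R\eee^{-9W}$. On each interval of $\mathcal W$, the function $\psi_\alpha$ is a constant multiple of $\eee^{-w/2}$. By Ingham's theorem, the primes with $w_p$ in that interval have $\sum1/p\ge\delta/(101W)$. Consequently,
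$$\Sigma(\alpha)\ge(400W)^{-1}\int_{\mathcal W}\psi_\alpha(w)^2\dd w.$$
Let $B$ be an independent Brownian motion, and let $\mathbf P$ denote probability with respect to $B$ alone. Put
$$\gamma_i:=V^{-1/2}\int_0^\infty m_X(w-h_i)\eee^{-\sigma w}\dd B(w)=\gamma_i'+\gamma_i'',$$
where $\gamma_i'$ is the integral over $\mathcal W$. Then $\Sigma$ dominates the covariance form of $(\gamma_i'/(20\ell))_i$, so the conditional probability of $\mathcal E$ is at most $\Pi+\eee^{-W}$, where
$$\Pi:=\mathbf P\{\max_i|\gamma_i'|\le40\ell b\}.$$
The variable $\Pi$ is $\F_{\exp(W)}$-measurable. It follows that
\begin{equation}\label{eq:Pi}
\mmp(\mathcal E)\le\mmp(\mathcal E\cap\{\Pi>2\eee^{-L}\})+2\eee^{-L}+\eee^{-W}.
\end{equation}

{\sc Step 3. The Gaussian maximum.} Assume that $\mathcal E'$ and the conclusion of Lemma~\ref{lem:density} hold. The variance of $\gamma_i''$ is then at most $4R\eee^{-8W}+N^2\eee^{2-2\ell^2}+V^{-1}\le\eee^{-\ell^2}$. Hence $\mathbf P\{\max_i|\gamma_i''|>b\}\le\eee^{-L}$. By \eqref{eq:laplace}, Plancherel's theorem and $\rho_2\le D_X$, the variance of $\sum\alpha_i\gamma_i$ is
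$$\gg\int\rho_2(t)\Big|\sum_i\alpha_i\eee^{-\sigma h_i}\eee^{-\ii th_i}\Big|^2\dd t.$$
Here $\eee^{-\sigma h_i}\ge\eee^{-1}$. Anderson's inequality now gives
$$\Pi\le\eee^{-L}+\mathbf P\{\max_i|\gamma_i|\le41\ell b\}\le\eee^{-L}+\mathbf P\{\max_i|\Xi_i|\le C\ell b\|\rho_2\|^{-1/2}\},$$
where the $\Xi_i$ are jointly normal with mean $0$, variance $1$ and correlations at most $\varepsilon:=3/L$. By the choice of $L$, we have $\ell^2b^2/\|\rho_2\|\ll N/\ell$. The last threshold is therefore smaller than $\theta:=(\log R)^{1/2}/3\asymp N^{1/2}$. With $Z_0,\dots,Z_R$ independent and standard normal, Slepian's inequality bounds the last probability by
\begin{align*}
\mathbf P\{\varepsilon^{1/2}Z_0+(1-\varepsilon)^{1/2}\max_{i\ge1}Z_i\le\theta\}&\le\mathbf P\{\varepsilon^{1/2}Z_0\le-\theta\}+\mathbf P\{Z_1\le3\theta\}^R\\
&\le\exp(-\theta^2L/6)+\exp(-R^{1/3})\le\eee^{-L}.
\end{align*}
Thus $\Pi\le2\eee^{-L}$. By \eqref{eq:Pi} and Lemma~\ref{lem:density}, $\mmp(\mathcal E)\le3\exp(-L\ell^{-76})$, as required.
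\end{proof}

\section{Proof of Proposition~\ref{prop:spread}}\label{sec:spread}

{\sc Plan of the proof.} We discard the points $t$ at which a partial Euler product crosses a barrier. What remains has a bounded density, and \eqref{eq:sample} turns this bound into concentration when the primes are revealed in groups. The price of the barrier is given by a classical ballot estimate, whose short proof we include.

\begin{lemma}\label{lem:ballot}
Let $S_k=\xi_1+\dots+\xi_k$, $k\le n$, where the $\xi_k$ are independent and centred, with $|\xi_k|\le1$. Put $v_k:=\me[S_k^2]$ and assume that $v_n\ge1$. For $h\ge1$, the event $A:=\{\max_kS_k<h\}$ satisfies $\mmp(A)\ll hv_n^{-1/2}$. If $h=1$, then also $\mmp(A)\gg v_n^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\tau$ be the first $k$ with $S_k\ge h$, and put $Z:=h-S_{\min(\tau,n)}$. Then $\me Z=h$, and $-1\le Z\le0$ off $A$. Hence $h\le\me[Z\1_A]\le h+1$. On $A$ we have $Z=(h-S_n)^+$. Both $\1_A$ and $(h-S_n)^+$ are decreasing functions of the $\xi_k$, so Harris's inequality gives $h+1\ge\mmp(A)\me|S_n|/2$. Since $\me[S_n^4]\le4v_n^2$, we have $\me|S_n|\gg v_n^{1/2}$, which proves the first claim. For $h=1$, that claim yields
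$$\me[Z^2]=1+\sum_k(v_k-v_{k-1})\mmp\{\tau\ge k\}\ll1+\sum_k\frac{v_k-v_{k-1}}{(1+v_{k-1})^{1/2}}\ll v_n^{1/2}.$$
It remains to note that $1\le(\me[Z\1_A])^2\le\mmp(A)\me[Z^2]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
We work conditionally on $\F_y$. All estimates are uniform in $t\in\mathcal T$.

{\sc Step 1. Construction of $\Gamma$.} Split the primes in $(y,z]$ into consecutive groups $\mathcal P_1,\dots,\mathcal P_J$, each with $1\le\sum r_p^2\le3$. Let $d_j$ be the sum of $r_p^2$ over the first $j$ groups, so that $J\le d_J=d$. Put
$$c_p(t):=r_p\cos(t\log p),\quad Y_j(t):=\sum_{p\in\mathcal P_j}f(p)c_p(t),\quad S_j:=Y_1+\dots+Y_j.$$
By \eqref{eq:osc} and partial summation, $\sum_{y<p\le z'}r_p^2\cos(2t\log p)=o(1)$ uniformly in $z'$. Therefore
\begin{equation}\label{eq:linear}
D_z/D_y=\exp(2S_J-d+o(1))\quad\text{and}\quad\me[\eee^{2S_j}]=\exp(d_j+o(1)).
\end{equation}
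Put $\beta_j:=2$ for $j<J$ and $\beta_J:=-d^{1/2}$. With $\chi$ as in Section~\ref{sec:upper}, define
$$G_j:=\frac{\eee^{2S_j}}{\me[\eee^{2S_j}]}\prod_{i\le j}\chi(Y_i-\log d)\,\chi(S_i-d_i-\beta_i)\quad\text{and}\quad\Gamma:=\frac{G_J}{\me G_J},$$
where $G_0=1$. The cutoffs ensure that $G_j\ll\exp(d_j+2\beta_j)$.

Let $\mmp^t$ be the measure with density $\eee^{2S_J(t)}/\me[\eee^{2S_J(t)}]$. Under $\mmp^t$, the variables $f(p)c_p$ are independent, with means $c_p\tanh(2c_p)$. Thus $S_j$ has mean $d_j+o(1)$, and $S_J$ has variance $d/2+o(1)$. Lemma~\ref{lem:ballot}, the central limit theorem and Hoeffding's inequality give, respectively,
$$\mmp^t\{S_j\le d_j+2\ \forall j\}\gg d^{-1/2},\quad\mmp^t\{S_J\le d-d^{1/2}\}\gg1,\quad\mmp^t\{Y_j\le\log d\ \forall j\}\ge1/2.$$
The three events are decreasing in the variables $f(p)c_p$. By Harris's inequality, $\me G_J\gg d^{-1/2}$. Together with \eqref{eq:linear}, this proves \eqref{eq:Gamma}.

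{\sc Step 2. One group of primes.} Let $\Gamma_j$ be the conditional expectation of $\Gamma$ given the first $j$ groups. Then $\Gamma_0=1$, $\Gamma_J=\Gamma$ and $\Gamma_j=G_j\pi_j(S_j)/\me G_J$, where
$$\pi_j(x):=\me^t\prod_{i>j}\chi(Y_i-\log d)\,\chi(x+S_i-S_j-d_i-\beta_i).$$
The first two derivatives of $\pi_j$ are $O(d^2)$, and $\eee^{2Y_j}\ll d^2$ on the support of the cutoff. Fix the signs in the first $j-1$ groups. Each of the variables
$$A_j:=\int\rho G_j\dd t\quad\text{and}\quad B_j:=\int\rho\Gamma_j\cos(ut)\dd t$$
then has the form $H=\int\rho(t)G_{j-1}(t)\Phi_t(Y_j(t))\dd t$, with $|\Phi_t'|\le d^5$ and $|\Phi_t''|\le d^5$.

Assume that $A_{j-1}\le2\|\rho\|$, and put $h(t):=\rho(t)G_{j-1}(t)\Phi_t'(Y_j(t))$. Taylor's formula gives
$$|H-H^{(p)}|\le2r_p|\widehat h(\log p)|+4r_p^2d^5\|\rho\|,\quad p\in\mathcal P_j.$$
Since $\rho$ is $(y,\kappa)$-spread,
$$\int h^2\le d^{10}A_{j-1}\sup(\rho G_{j-1})\ll d^{10}\lambda(y)\eee^{d_{j-1}}\|\rho\|^2/\kappa.$$
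The primes in $\mathcal P_j$ satisfy $\log p\gg\lambda(p)\ge\lambda(y)\eee^{d_{j-1}}$. Also, $\|\rho\|\le\ell^3\sup\rho$ forces $\kappa\le\ell^3\lambda(y)\le y$. By \eqref{eq:sample},
$$\sum_{p\in\mathcal P_j}|H-H^{(p)}|^2\ll\ell^6d^{10}\|\rho\|^2/\kappa+d^{10}\|\rho\|^2/y\ll d^{16}\|\rho\|^2/\kappa.$$
Apply \eqref{eq:cube} to $H$ and $-H$. The conditional probability that $H$ differs from its conditional mean by more than $\varepsilon\|\rho\|/J$ is at most $2\exp(-c\varepsilon^2\kappa d^{-18})$.

{\sc Step 3. All the groups.} The sequence $(A_j)$ is a supermartingale starting at $\|\rho\|$, and $(B_j)$ is a martingale. Until one of them first deviates from its conditional mean by more than $\varepsilon\|\rho\|/J$, we have $A_j\le2\|\rho\|$, so Step~2 applies. Such a deviation thus occurs with probability at most $4J\exp(-c\varepsilon^2\kappa d^{-18})$. If none occurs, then $|B_J-B_0|\le\varepsilon\|\rho\|$. This proves \eqref{eq:conc}.
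\end{proof}

\section{Proof of Theorem~\ref{thm:main} -- the lower bound}\label{sec:lower}

\subsection{The strategy}

The local notation of Sections~\ref{sec:upper} and~\ref{sec:spread} is no longer in force. Put $L:=\Lambda\ell^{20}$. Let $p_1<p_2<\dots$ be the primes, and let $y\in[\eee^L,4\eee^L]$ be a prime of even index. Merge the couples $\{p_{2i-1},p_{2i}\}$ with $p_{2i}\le y$ into \emph{blocks} according to the value of $\lfloor L\log\log p_{2i}\rfloor$. There are $O(L\ell)$ blocks, each consisting of an even number of consecutive primes. Put $v_B:=\log\max B$. By Ingham's theorem,
\begin{equation}\label{eq:diam}
|\log(p/q)|\ll v_B/L+\eee^{-v_B/3}\ll1,\quad p,q\in B.
\end{equation}
Consider the event
$$\mathcal A:=\Big\{\Big|\sum_{p\in B}f(p)\Big|\le L^{-2}|B|^{1/2}\text{ for every block }B\Big\}.$$
As $|B|$ is even, Stirling's formula shows that each condition has probability $\gg L^{-2}$. Hence $\mmp(\mathcal A)\ge\exp(-CL\ell^2)$.

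\begin{proposition}\label{prop:lower}
There is a $u_0$ such that, for all large $X$, with conditional probability at least $1/2$ given $\mathcal A$,
$$|m(u)|\le u^{-1/4}+\ell^9L^{-1/2}(\log u)^{1/4}\quad\text{for all }u_0\le u\le U.$$
\end{proposition}

Since $\log u\le N$ and $a<1/4$, the second term is at most $\ell^{-1}(\log u)^a$. The first is at most $K(\log u)^a/2$ for $u\ge\log x_0$ if $x_0$ is large. Therefore $\mmp(\mathcal E)\ge\mmp(\mathcal A)/2\ge\exp(-\Lambda\ell^{23})$. Together with Proposition~\ref{prop:upper}, this proves Theorem~\ref{thm:main}.

For the rest of the section, $\mmp$ and $\me$ refer to the law conditioned on $\mathcal A$. It can be generated as follows, independently in each block.
\begin{enumerate}
\item Sample the block sum $s$. Choose $|s|$ \emph{surplus} primes uniformly and give them the sign of $s$.
\item Choose a uniformly distributed perfect matching of the remaining primes.
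\item Give each matched pair $p<q$ the signs $(\epsilon,-\epsilon)$, with an independent symmetric sign $\epsilon$.
\end{enumerate}
Indeed, the result is exchangeable within each block and has the correct sum. The signs at $p>y$ are not affected by the conditioning. Since $|B|\ll\min B$,
\begin{equation}\label{eq:surplus}
\sum_{p\text{ surplus}}p^{-1/2}\ll\ell/L.
\end{equation}
Let $f^\circ$ and $m^\circ$ be obtained from $f$ and $m$ by putting $f^\circ(p)=0$ at the surplus primes.

A \emph{step} is a matched pair or a single prime exceeding $y$. We list the pairs block by block, and then the single primes in increasing order. For the $k$th step, put $v_k:=v_B$ if it is a pair in $B$, and $v_k:=\log p$ if it is a single prime $p$. Let $k(v)$ be the number of steps with $v_k\le v$. Define $T_n\psi(u):=n^{-1/2}\psi(u-\log n)$, $\psi_0(u):=\eee^{-u/2}\1_{\{u\ge0\}}$ and
\begin{equation}\label{eq:rec}
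\psi_k:=\begin{cases}(1+\epsilon_k(T_p-T_q)-T_{pq})\psi_{k-1}&\text{for a pair }p<q,\\(1+\epsilon_kT_p)\psi_{k-1}&\text{for a single prime }p,\end{cases}
\end{equation}
where $\epsilon_k=f(p)$. Then $\psi_k$ is the part of $m^\circ$ that involves only the first $k$ steps. Given the matching, the $\epsilon_k$ are independent symmetric signs.

\subsection{Auxiliary results}

Put $I(v):=\int\psi_{k(v)}^2$. By Plancherel's theorem, $I(v)=(2\pi)^{-1}\int|\Phi_v(t)|^2(1/4+t^2)^{-1}\dd t$, where $\Phi_v(t)$ is the product of $1+f(p)p^{-1/2-\ii t}$ over the primes in the first $k(v)$ steps. Without conditioning, $I(v)$ would have mean of order $v$. The next lemma shows that $\mathcal A$ saves a factor of nearly $L$.

\begin{lemma}\label{lem:flat}
Put $\tau:=3+|t|$. For $1\le v\le\log y$,
\begin{equation}\label{eq:flat}
\me|\Phi_v(t)|^2\ll(\log\tau)^6\big(1+v\min(1,\tau/L)\big).
\end{equation}
Consequently, $\me I(v)\ll1+\ell^7v/L$ for all $v\ge1$.
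\end{lemma}
\begin{proof}
With $c_p:=p^{-1/2}\cos(t\log p)$, we have
\begin{equation}\label{eq:logfactor}
\log|1+f(p)p^{-1/2-\ii t}|^2=2f(p)c_p-p^{-1}\cos(2t\log p)+O(p^{-3/2}).
\end{equation}
Averaging over the $\epsilon_k$ and using \eqref{eq:surplus}, we obtain
$$\me|\Phi_v(t)|^2\ll\prod_{B:\,v_B\le v}\exp\Big(-\sum_{p\in B}\frac{\cos(2t\log p)}p\Big)\me[\eee^{Z_B}],\quad Z_B:=2\sum_{\text{pairs in }B}(c_p-c_q)^2.$$
Note that $Z_B\le4\sum_{p\in B}1/p\ll1/v_B$.

The blocks with $v_B\le3\log\tau$ have $\sum Z_B\le4\log\log\tau+O(1)$. By \eqref{eq:diam}, those with $3\log\tau<v_B\le L/\tau$ have
$$\sum Z_B\ll\frac{\tau^2}{L^2}\sum_{\log p\le L/\tau}\frac{(\log p)^2}p+\tau^2\sum_{p\gg\tau^3}p^{-5/3}\ll1.$$
In view of \eqref{eq:osclow}, these two families together contribute $O((\log\tau)^6)$ to the product.

Each remaining block has $\eee^{v_B}>\max(\tau^3,\eee^{L/\tau})\ge L^2$. If it has $n$ non-surplus primes, any two of them are matched with probability $1/(n-1)$. The sum of $(c_p-c_q)^2$ over all unordered pairs of these primes is at most $n\sum c_p^2$. Hence $\me Z_B\le2\sum_{p\in B}c_p^2+O(L^{-2})$ and
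$$\log\me[\eee^{Z_B}]\le\sum_{p\in B}\frac{1+\cos(2t\log p)}p+O\Big(L^{-2}+\sum_{p\in B}\frac1{p\log p}\Big).$$
The error terms sum to $O(1)$ and the cosines cancel. These blocks therefore contribute $\ll\exp(\sum1/p)\ll1+v\min(1,\tau/L)$, which proves \eqref{eq:flat}. Integration gives the bound for $\me I(v)$ when $v\le\log y$. Each later prime $p$ multiplies the expectation by $1+1/p$.
\end{proof}

For dyadic $V$, put $\Psi_V(w):=\max_{k(V)\le k\le k(2V)}|\psi_k(w)|$.

\begin{lemma}\label{lem:energy}
There is a $V_0$ such that, with probability at least $3/4$,
\begin{equation}\label{eq:energy}
\int\Psi_V^2\le V^{1/3}+\frac{\ell^{15}V}{L(\log V)^{1/2}}\quad\text{for all dyadic }V\in[V_0,2U].
\end{equation}
\end{lemma}
\begin{proof}
{\sc Step 1. The range $V\le\exp(\ell^2)$.} Fix the matching and write $\|\psi\|^2$ for the conditional expectation of $\int\psi^2$. By \eqref{eq:rec} and orthogonality, $\|\psi_k\|^2\le(1+C/p)\|\psi_{k-1}\|^2$. The primes in the steps $k(V)<k\le k(2V)$ have $\sum1/p\ll1$, so $\|\psi_k\|\ll\|\psi_{k(V)}\|$ in this range. Apply Doob's inequality, for each $w$, to the sum of the terms of \eqref{eq:rec} containing $\epsilon_k$, and the triangle inequality to the terms $T_{pq}\psi_{k-1}$. This gives $\|\Psi_V\|\ll\|\psi_{k(V)}\|$. By Lemma~\ref{lem:flat} and Markov's inequality, \eqref{eq:energy} fails at $V$ with probability $O(V^{-1/3}+\ell^{-7})$. The sum over the present range is less than $1/8$ if $V_0$ is large.

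{\sc Step 2. A bound for $I(v)$ when $v$ is large.} Let $j\in[\ell^2/2,2N]$ be dyadic. Denote by $\mathcal B_j$ the event that
$$|F_z(\ii t)/F_y(\ii t)|\le\eee^{\ell^2}\log z\quad\text{for all }|t|\le LN\text{ and }y<z\le\exp(\eee^j).$$
The supremum over $t$ of the squared left-hand side is a submartingale in $z$. Apply \eqref{eq:sup} and the maximal inequality on each range $i-1<\log\log z\le i$, $i\le2N$. All the events $\mathcal B_j$ hold outside a set of probability $O(LN^2\eee^{-2\ell^2})=o(1)$.

Fix $|t|\le LN$ and tilt the signs at $y<p\le\exp(\eee^j)$ by the factors $|1+f(p)p^{-1/2-\ii t}|^2$. They remain independent, and $f(p)$ acquires the mean $2c_p/(1+1/p)$. By \eqref{eq:logfactor}, the variable $\log|1+f(p)p^{-1/2-\ii t}|$ has mean and variance
$$\frac{2+\cos(2t\log p)}{2p}+O(p^{-3/2})\quad\text{and}\quad\frac{1+\cos(2t\log p)}{2p}+O(p^{-3/2}).$$
By \eqref{eq:osclow}, the means up to $z$ sum to at least $\log\log z-C\ell$, and the total variance is at least $j/3$. On $\mathcal B_j$ the centred partial sums thus stay below $2\ell^2$. Lemma~\ref{lem:ballot} bounds the tilted probability of $\mathcal B_j$ by $O(\ell^2j^{-1/2})$. For $|t|>LN$ we use the trivial bound $1$. By independence and \eqref{eq:flat},
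$$\me[I(\eee^j)\1_{\mathcal B_j}]\ll\eee^jL^{-1}\big(\ell^9j^{-1/2}+\ell^6N^{-1}\big)\ll\ell^9\eee^jL^{-1}j^{-1/2}.$$
The process $I(v)\prod_{y<p\le\eee^v}(1+1/p)^{-1}$, $v\ge\eee^j$, is a nonnegative martingale. By the maximal inequality, on $\mathcal B_j$ and outside an event of probability $O(\ell^{-2})$, we have $I(v)\le\ell^{11}vL^{-1}j^{-1/2}$ for all $v\ge\eee^j$. There are $O(\ell)$ values of $j$. Hence, with probability $1-o(1)$, for each dyadic $V\in(\exp(\ell^2),2U]$,
\begin{equation}\label{eq:IA}
\max_{V\le v\le2V}I(v)\le A_V:=3\ell^{11}VL^{-1}(\log V)^{-1/2}.
\end{equation}

{\sc Step 3. From $I$ to $\Psi_V$.} For such $V$ all the steps are single primes. Assume that $I(V)\le A_V$, and stop the martingale $(\psi_k)_{k(V)\le k\le k(2V)}$ when $\int\psi_k^2$ first exceeds $A_V$. The stopped functions $\tilde\psi_k$ satisfy $\int\tilde\psi_k^2\le4A_V$. Put $H_k:=\int\max_{k(V)\le i\le k}\tilde\psi_i^2$, $H_{k(V)-1}:=0$ and $H:=H_{k(2V)}$. By Doob's inequality, the conditional expectation of $H-H_{k-1}$ given the first $k$ steps is at most $16A_V$. For a positive integer $r$,
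$$H^r\le r!\sum_{k_1\le\dots\le k_r}\prod_{i\le r}(H_{k_i}-H_{k_i-1}),$$
and successive conditioning yields $\me[H^r]\le r!(16A_V)^r$. Thus $\mmp\{H>\ell^2A_V\}\le2\exp(-\ell^2/32)$. The sum of these bounds over the $O(N)$ values of $V$ is $o(1)$. When \eqref{eq:IA} holds, $H=\int\Psi_V^2$, and the lemma follows.
\end{proof}

For a large dyadic $W\le2U$, put $\delta:=W^{-20}$, and let $V_*$ be the largest dyadic number not exceeding $W(\log W)^{-2}$. Define
$$\omega(w):=\sup_k\sup_{|h|\le2\delta}|\psi_k(w+h)-\psi_k(w)|\quad\text{and}\quad\nu_V(w):=\frac1{2\delta}\sum(pq)^{-1/2}\1_{\{|w-\log(pq)|\le\delta\}},$$
where the sum is over the pairs among the steps $k(V)<k\le k(2V)$.

\begin{lemma}\label{lem:crude}
With probability $1-O(W^{-1/20})$, the following statements hold:
\begin{enumerate}
\item[(i)] $\int_{-\infty}^W\omega^2\le W^{-10}$;
\item[(ii)] $|\psi_{k(V_*)}(u)|\le1/W$ for $W/2\le u\le W$;
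\item[(iii)] $\int\nu_V^2\le W^{-9/10}$ for all dyadic $V\in[V_*,W]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix the matching and consider the integers $n\le\eee^{W+1}$ with $f^\circ(n)\ne0$. Let $\kappa(n)\ll\eee^W$ be the last step containing a prime factor of $n$, with $\kappa(1)=0$. Let $S(n)$ be the set of steps containing exactly one prime factor of $n$. Then $f^\circ(n)=\pm\prod_{k\in S(n)}\epsilon_k$, with a nonrandom sign. For any family of disjoint sets $\mathcal R$ of such integers, orthogonality gives
\begin{equation}\label{eq:disjoint}
\sum_{\mathcal R}\me\Big(\sum_{n\in\mathcal R}\frac{f^\circ(n)}{n^{1/2}}\Big)^2\le\sum_S\Big(\sum_{S(n)=S}n^{-1/2}\Big)^2\le\prod_{p\ll\eee^W}(1+3/p)\ll W^3.
\end{equation}
Here we used that a pair contributes the factor $(1+(pq)^{-1/2})^2+(p^{-1/2}+q^{-1/2})^2\le(1+3/p)(1+3/q)$.

We now use the Rademacher--Menshov device. A \emph{rectangle} is a set $\{n\in J:\kappa(n)\in J'\}$, where $J$ and $J'$ are intervals of the form $[i2^r,(i+1)2^r)$ with integers $i\ge0$ and $0\le r\ll W$. The rectangles form $O(W^2)$ disjoint families. Let $\mathcal Z$ be the sum of $(\sum_{n\in\mathcal R}f^\circ(n)n^{-1/2})^2$ over all rectangles. By \eqref{eq:disjoint}, $\mathcal Z\le W^7$ with probability $1-O(W^{-2})$.

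Put $E_k(w):=\sum_{n\le\eee^w,\,\kappa(n)\le k}f^\circ(n)n^{-1/2}$ for $w\le W+1$. Each increment of $E_k$ is a sum over $O(W^2)$ disjoint rectangles. By the Cauchy--Schwarz inequality, $E_k^2\ll W^2\mathcal Z$, and partial summation gives $\psi_k^2\ll W^2\mathcal Z$. Further, $\psi_k(w)=E_k(w)-\frac12\int_{-\infty}^w\psi_k$. A nonempty rectangle is contained in $\{n:|\log n-w|\le2\delta\}$ only for a set of $w$ of measure at most $4\delta$. Hence
$$\int_{-\infty}^W\omega^2\ll\delta W^2\mathcal Z+\delta^2W^3\mathcal Z\ll W^{-11}.$$

(ii) Define $\mathcal Z'$ as $\mathcal Z$, using only the integers $n>\eee^{W/4}$ with $\kappa(n)\le k(V_*)$. For these, $n^{-1/2}\le\eee^{-W/(4V_*)}n^{-1/2+1/V_*}$, and their prime factors satisfy $p^{1/V_*}\le\eee$. The computation \eqref{eq:disjoint} now gives $\me\mathcal Z'\le W^C\exp(-(\log W)^2/2)$. By partial summation, $|\psi_{k(V_*)}(u)|\ll W(\mathcal Z')^{1/2}+\eee^{-W/8}W\mathcal Z^{1/2}$ for $W/2\le u\le W$. Markov's inequality proves (ii).

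(iii) Fix the surplus primes. A block $B$ contributes $O(\min(V^{-1},\delta^{-1}\sum_{q\in B}1/q))$ to $\me\nu_V(w)$, as one sees by fixing $p$ and summing over $q$ with \eqref{eq:BT}. It contributes only if $[\log\min B,v_B]$ meets $[w/2-\delta,w/2+\delta]$. For all but two such blocks the former interval is contained in the latter. Using \eqref{eq:BT} again, we obtain $\me\nu_V(w)\ll1/V$.

In a uniform matching of $n\ge4$ points, two given disjoint edges occur with probability $1/((n-1)(n-3))\le3/(n-1)^2$. Different blocks are independent. Therefore
$$\me[\nu_V(w)^2]\le3(\me\nu_V(w))^2+C\delta^{-1}\eee^{-V}\me\nu_V(w)\ll V^{-1}\me\nu_V(w).$$
Since $\int\nu_V\ll1$, we have $\me\int\nu_V^2\ll1/V$. Markov's inequality and summation over $V$ complete the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

Let $W\le2U$ be large and dyadic, and let $u\in[W/2,W]$. Summing \eqref{eq:rec}, we obtain
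\begin{equation}\label{eq:decomp}
m^\circ(u)=\psi_{k(V_*)}(u)-\sum_{\text{pairs}}T_{pq}\psi_{k-1}(u)+\sum_k\epsilon_kb_k(u),
\end{equation}
where $k(V_*)<k\le k(2W)$ in both sums, and $b_k$ is $(T_p-T_q)\psi_{k-1}$ or $T_p\psi_{k-1}$. We split the sums into the ranges $k(V)<k\le k(2V)$ with dyadic $V\in[V_*,W]$. There are $O(\log\log W)=O(\ell)$ such ranges. Let $\mathcal G_W$ be the event that \eqref{eq:energy} and the conclusions of Lemma~\ref{lem:crude} hold. On $\mathcal G_W$, the first term in \eqref{eq:decomp} is at most $1/W$ in modulus.

{\sc The second term.} Pairs occur only if $V\le2L$, and then \eqref{eq:energy} gives $\int\Psi_V^2\le2V^{1/3}$. On $\mathcal G_W$, by the Cauchy--Schwarz inequality, one range contributes at most
$$\int\nu_V(w)(\Psi_V+\omega)(u-w)\dd w\ll W^{-9/20+1/6}.$$
The second term is therefore $O(W^{-0.27})$.

{\sc The third term.} We have $\Psi_V(u-\log p)\le\Psi_V(w)+\omega(w)$ whenever $|w-u+\log p|\le\delta$. Averaging over $w$ and applying \eqref{eq:BT}, we obtain, on $\mathcal G_W$,
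$$\sum_kb_k(u)^2\le C\sum_V\frac1V\int_{-\infty}^W(\Psi_V+\omega)^2\le\Theta:=C\Big(W^{-3/5}+\frac{\ell^{16}}{L(\log W)^{1/2}}\Big).$$
In the same way, if $|u-u'|\le\delta$, then $\sum_k(b_k(u)-b_k(u'))^2\le C\sum_VV^{-1}\int_{-\infty}^W\omega^2\le W^{-10}$.

For predictable coefficients $\alpha_k$ and $r,v>0$, one has (Lemma~2.4 in \cite{BI1})
$$\mmp\Big\{\Big|\sum\epsilon_k\alpha_k\Big|\ge r,\ \sum\alpha_k^2\le v\Big\}\le2\eee^{-r^2/(2v)}.$$
Apply this with $\alpha_k=b_k(u')$, $v=\Theta$ and $r=7(\Theta\log W)^{1/2}$ at each of the at most $W^{21}$ points $u'\in\delta\mathbb Z\cap[W/2,W]$. Apply it again for each integer $n$ with $u=\log n\in[W/2,W]$, taking the nearest grid point $u'$, $\alpha_k=b_k(u)-b_k(u')$, $v=W^{-10}$ and $r=1/W$. The total probability is $O(W^{-3})$. Thus, when \eqref{eq:energy} holds, outside an event of probability $O(W^{-1/20})$,
\begin{equation}\label{eq:final}
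|m^\circ(u)|\ll u^{-0.27}+\ell^8L^{-1/2}(\log u)^{1/4}
\end{equation}
for all $u=\log n\in[W/2,W]$.

Sum the exceptional probabilities over dyadic $W\ge W_0$, with $W_0$ a large constant, and note that $|m^\circ(u)|\le|m^\circ(\log\lfloor\eee^u\rfloor)|$. With probability at least $1/2$, inequality \eqref{eq:final} holds for all $W_0\le u\le U$. Finally, $m=\prod_{p\text{ surplus}}(1+f(p)T_p)\,m^\circ$, so \eqref{eq:surplus} gives
$$|m(u)-m^\circ(u)|\ll\ell L^{-1}\sup_{w\le u}|m^\circ(w)|.$$
Since $|m^\circ(w)|\le\eee^{W_0/2}$ for $w\le W_0$, the proposition follows. \qed

\section{Proof of Corollary~\ref{cor:legendre}}\label{sec:legendre}

The probabilities in Corollary~\ref{cor:first} are much larger than $1/U$, so a crude comparison suffices. We write $m'$ and $F_X'$ for the analogues of $m$ and $F_X$ built from other signs $f'(p)$.

\begin{lemma}\label{lem:couple}
There is an absolute constant $A$ with the following property. Let $(f'(p))_{p\le X}$ be random signs such that $|\me\prod_{p\mid n}f'(p)|\le\exp(-U^A)$ for all squarefree $n$ with $1<n\le\exp(U^A)$ and $P(n)\le X$. Then $f$ and $f'$ can be coupled so that $\sup_{u\le U}|m(u)-m'(u)|\le5/U$ with probability $1-O(1/U)$.
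\end{lemma}
\begin{proof}
Put $\delta:=U^{-100}$, $T:=U^{102}$ and $z:=T^{10}$. We discard events of probability $O(1/U)$ without further mention. If $A$ is large, all the second and fourth moments used below differ for $f$ and $f'$ by $O(\eee^{-U})$.

{\sc Step 1. Smoothing.} Let $J\subset[1,x]$ be an interval of integers, with $x\le\eee^{U+1}$. By the inequalities of Bonami and H\"older, see Lemma~2.2 in \cite{LTW} and its proof,
$$\me\Big(\sum_{n\in J,\,P(n)\le X}f(n)\Big)^4\le\Big(\sum_{n\in J}(\mu(n))^2\prod_{p\mid n}3\Big)^2\ll|J|^{4/3}x^{2/3}U^{18}.$$
As $4/3>1$, dyadic subdivision gives the same bound for the maximum over subintervals of $J$. Write $M_X(\eee^u)=\eee^{u/2}m_X(u)$ and take a union bound over $O(U/\delta)$ intervals. We find that $|M_X(\eee^{u+h})-M_X(\eee^u)|\le\eee^{u/2}/U$ for $|h|\le\delta$ and $\log z\le u\le U$. Average $M_X(\eee^{u+h})$ over a centred normal $h$ with standard deviation $\delta/U$, using $|M_X(x)|\le x$ when $|h|>\delta$. This gives
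$$\Big|m(u)-\frac1{2\pi\ii}\int_{1-\ii\infty}^{1+\ii\infty}F_X(s)\exp\Big(su+\frac{U^2(s+1/2)^2}{2T^2}\Big)\frac{{\rm d}s}{s+1/2}\Big|\le\frac2U.$$
Move the part $|\operatorname{Im}s|\le T$ of the contour to the imaginary axis. The sum $\sum_{p\le X}f(p)p^{-1/2-s}$ and its derivative have mean modulus $O(U)$ for $\operatorname{Re}s\ge0$. By Markov's inequality, $|F_X|\le\exp(U^2/4)$ on the two horizontal segments. Thus all parts of the contour off the imaginary axis contribute $o(1/U)$. The same statements hold for $f'$.

By \eqref{eq:sup}, $\sup_{|t|\le T}|F_X(\ii t)|\le T$. It therefore suffices to find a coupling in which $f(p)=f'(p)$ for $p\le z$ and $\log F_X(\ii t)-\log F_X'(\ii t)=O(T^{-5})$ for $|t|\le T$.

{\sc Step 2. Reduction to few variables.} For $z<p\le X$, put $j(p):=\lfloor z\log p\rfloor$, and let $Y_j:=\sum_{j(p)=j}f(p)p^{-1/2}$. Then
$$\log\frac{F_X(\ii t)}{F_z(\ii t)}=\sum_jY_j\eee^{-\ii tj/z}-\frac12\sum_{z<p\le X}p^{-1-2\ii t}+r(t)+O(z^{-1/2}),$$
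where $r(t):=\sum f(p)p^{-1/2}(p^{-\ii t}-\eee^{-\ii tj(p)/z})$. We have $r(0)=0$, and the derivative of $r$ has mean modulus $O(TU^2/z)$ for $|t|\le T$. Hence $\sup_{|t|\le T}|r(t)|\le T^{-5}$, and likewise for $f'$. Let $\mathbf Y$ be the vector formed by the signs $f(p)$, $p\le z$, and the sums $Y_j$. Its dimension is $d\le2zU$. It suffices to couple $\mathbf Y$ with its analogue $\mathbf Y'$ so that all coordinates differ by at most $z^{-2}$.

{\sc Step 3. The coupling.} For $\xi\in\mr^d$, we have $\xi\cdot\mathbf Y=\sum\alpha_pf(p)$ with $\sum\alpha_p^2\le|\xi|^2$. Let $|\xi|\le z^5$ and $k:=2\lceil z^{11}\rceil$. The first $k$ moments of $\xi\cdot\mathbf Y$ and $\xi\cdot\mathbf Y'$ differ by at most $(Xz^5)^k\exp(-U^A)\le\eee^{-k}$ if $A$ is large. Also, $\me(\xi\cdot\mathbf Y)^k/k!\le(\eee|\xi|^2/k)^{k/2}\le\eee^{-k}$. By Taylor's formula, the characteristic functions differ by $O(\eee^{-k})$ at $\xi$.

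Add to each coordinate of $\mathbf Y$ and $\mathbf Y'$ an independent centred normal variable with standard deviation $z^{-3}$. By Fourier inversion, the two resulting densities differ by at most $z^{O(d)}\exp(-z^4/4)$. By Chebyshev's inequality, each gives mass $O(d/z^2)$ to the complement of $[-z,z]^d$. Their total variation distance is thus $O(1/U)$. Couple the perturbed vectors so that they coincide, and then sample $f$ and $f'$ from their conditional laws. All the added variables are smaller than $z^{-2}/2$ in modulus, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:legendre}]
Put $\eta:=1/(3A)$ and $X:=\exp((\log Q)^\eta)$. Let $q$ be a uniformly chosen prime in $(Q,2Q]$, and put $f''(p):=-(\frac pq)$ for $p\le X$. For squarefree $n>1$, the map $q\mapsto(\frac nq)$ is given by a primitive real character of conductor $n$ or $4n$. The prime number theorem for characters and the Landau--Page theorem, see Chapter~11 of \cite{MV}, show that its mean is $O(\exp(-c(\log Q)^{1/2}))$ for all such $n\le\exp((\log Q)^{1/3})$, with at most one exception $n_*$. Moreover, $n_*\to\infty$ as $Q\to\infty$, and hence $p_*:=P(n_*)\to\infty$.

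If $n_*$ exists and $p_*\le X$, let $f'$ be obtained from $f''$ by replacing $f''(p_*)$ with an independent symmetric sign. Otherwise put $f'=f''$. Then Lemma~\ref{lem:couple} applies to $f'$. Reversing the sign at $p_*$ amounts to applying the operator $(1\pm T_{p_*})(1\mp T_{p_*})^{-1}$. Therefore, if one of $m'$, $m''$ is bounded by a constant on $[0,U]$, the two differ by $o(1)$ there. It follows that the probability of \eqref{eq:legendre} lies between $\mmp(\mathcal E_{K/2})-O(1/U)$ and $\mmp(\mathcal E_{2K})+O(1/U)$, where $\mathcal E_{K'}$ is the event $\mathcal E(X)$ with $a=0$ and constant $K'$. Since $N=\eta\log\log Q$ and $1/U=\eee^{-N}$, Theorem~\ref{thm:main} gives the result.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AX1} R. Angelo and M. W. Xu, On a Tur\'an conjecture and random multiplicative functions. arXiv:2205.05822.
\bibitem{AX2} R. Angelo and M. W. Xu, Oscillations of random multiplicative functions under initial bias. arXiv:2411.14447.
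\bibitem{BOW} N. Barashkov, J. Oikarinen and M. D. Wong, Small deviations of Gaussian multiplicative chaos and the free energy of the two-dimensional massless Sinh--Gordon model. arXiv:2408.16574.
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration inequalities}. Oxford University Press, 2013.
\bibitem{Breiman} L. Breiman, First exit times from a square root boundary. \emph{Proc. Fifth Berkeley Symp. Math. Statist. Probab.}, Vol.~II, Part~2 (1967), 9--16.
\bibitem{BI1} D. Buraczewski and A. Iksanov, A law of the iterated logarithm for random multiplicative functions on integers with a large prime factor. arXiv:2610.40707.
\bibitem{BI2} D. Buraczewski and A. Iksanov, A self-normalized law of the iterated logarithm for Rademacher random multiplicative functions. arXiv:2610.40605.
\bibitem{Caich} R. Caich, Almost sure upper bound for random multiplicative functions. arXiv:2304.00943.
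\bibitem{DPC} B. Durkan and A. Pearce-Crump, A sharp almost sure upper bound for partial sums of random multiplicative functions. arXiv:2607.29429.
\bibitem{H20} A. J. Harper, Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos. \emph{Forum Math. Pi} 8 (2020), e1.
\bibitem{H23} A. J. Harper, Almost sure large fluctuations of random multiplicative functions. \emph{Int. Math. Res. Not.} (2023), 2095--2138.
\bibitem{Ingham} A. E. Ingham, On the difference between consecutive primes. \emph{Quart. J. Math.} 8 (1937), 255--266.
\bibitem{Kal} A. Kalmynin, Quadratic characters with positive partial sums. arXiv:2105.06910.
\bibitem{Kuch} P. Kucheriaviy, Positivity of partial sums of a random multiplicative function and corresponding problems for the Legendre symbol. arXiv:2510.25691.
\bibitem{LRV} H. Lacoin, R. Rhodes and V. Vargas, Path integral for quantum Mabuchi K-energy. arXiv:1807.01758.
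\bibitem{LTW} Y.-K. Lau, G. Tenenbaum and J. Wu, On mean values of random multiplicative functions. \emph{Proc. Amer. Math. Soc.} 141 (2013), 409--420.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number theory I. Classical theory}. Cambridge University Press, 2007.
\bibitem{OtR} A. M. Odlyzko and H. J. J. te Riele, Disproof of the Mertens conjecture. \emph{J. Reine Angew. Math.} 357 (1985), 138--160.
\bibitem{Remy} G. Remy, The Fyodorov--Bouchaud formula and Liouville conformal field theory. \emph{Duke Math. J.} 169 (2020), 177--211.
\bibitem{Ver} W. Verreault, Almost sure upper bound for sums of random multiplicative functions and critical chaos. arXiv:2608.21354.
\bibitem{Wintner} A. Wintner, Random factorizations and Riemann's hypothesis. \emph{Duke Math. J.} 11 (1944), 267--275.
\end{thebibliography}

\end{document}
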